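\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\F{\mathbb F}\def\S{\mathbb S}
\def\RP{\mathbb{RP}}\def\CP{\mathbb{CP}}
\def\cE{\mathcal E}\def\Diff{\mathrm{Diff}}\def\Sq{\mathrm{Sq}}
\def\wh{\widehat}

\title{Exotic Zoll spheres through parametrized torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Besse asked whether a manifold whose geodesics are all simple closed curves of one length is diffeomorphic to a compact rank one symmetric space. We study this question for even-dimensional homotopy spheres using three ingredients: (1) a smooth bundle of paths over the space of unordered pairs of points; (2) a linear model for its pullback to ordered pairs; (3) a logarithm, built from the cyclotomic trace, which detects the cokernel of $J$.

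We deduce that a Zoll homotopy sphere of even dimension $m\ge6$ has order at most two in the group of homotopy spheres. In dimensions $8$, $14$ and $16$, each of which has an exotic sphere, every Zoll homotopy sphere is standard.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations and overview}

A Riemannian metric is \textbf{Zoll}, or an SC-metric, if all its geodesics are simple closed curves of the same length. By Bott and Samelson \cite{Bott,Sam}, a Zoll manifold has the integral cohomology ring of a compact rank one symmetric space. Their theorem leaves the smooth structure undetermined.

\begin{question}[{\cite[7.72]{Besse}}]\label{q}
Is every Zoll manifold diffeomorphic to a compact rank one symmetric space?
\end{question}

The question is recalled as open in \cite[\S3.1]{COS}. Its first test case is that of homotopy spheres. The proof of Bott and Samelson only uses the geodesics through one point, and these do not determine the smooth structure: B\'erard-Bergery \cite{BB} found an exotic $10$-sphere on which all geodesics through some point are closed and of equal length. We know of no published result that excludes a Zoll metric on any exotic sphere.

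Write $\Theta_m$ for the group of oriented homotopy $m$-spheres.

\begin{thm}\label{t:order}
Let $\Sigma$ be a homotopy sphere of even dimension $m\ge 6$ with a Zoll metric. Then $2\Sigma=0$ in $\Theta_m$. Equivalently, $\Sigma$ admits an orientation-reversing diffeomorphism.
\end{thm}

For example, this excludes four of the five exotic elements of $\Theta_{10}\cong\Z/6$ and twenty-two of the twenty-three in $\Theta_{20}\cong\Z/24$. For each odd prime $p$ it excludes the spheres of order $p$ in dimension $2p(p-1)-2$. The method also applies to spheres of order two.

\begin{thm}\label{t:low}
\begin{enumerate}[(1)]
\item A Zoll homotopy sphere of dimension $8$, $14$ or $16$ is diffeomorphic to the standard sphere.
\item For every $j\ge3$, some exotic sphere of dimension $2^j$ has no Zoll metric.
\end{enumerate}
\end{thm}

Part (1) answers Question \ref{q} for homotopy spheres in these three dimensions.

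\begin{rmk}
We do not answer Question \ref{q} in all even dimensions. Some spheres of order two remain undecided by our argument, the first in dimension $10$. We use that the geodesics are simple in Lemma \ref{l:radial}, and that $m$ is even in Lemma \ref{l:disc} and Section \ref{s:proof}.
\end{rmk}

\subsection{Path bundles and antipodal symmetry}

Suppose the geodesics have length $1$. Then no geodesic of length $1$ joins two distinct points. The paths of energy at most $1$ between two distinct points therefore form a smooth fibre bundle, after finite-dimensional approximation. By reversing paths, this bundle descends to \emph{unordered} pairs, hence to $\RP^m$. On the other hand, if one endpoint is held fixed and the other is allowed to move, Morse theory identifies the bundle with a thickening of the unit tangent bundle.

A homotopy sphere has a Pontryagin--Thom class $\theta\in\pi_m^s$, well defined modulo the image of $J$. Comparing the two descriptions shows that this class behaves as if $\Sigma$ had a smooth antipodal map. The statement involves a homomorphism $\ell$ from the $p$-part of $\pi_m^s$ to itself, defined in Section \ref{s:review}. Let $q:S^m\to\RP^m$ be the covering map.

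\begin{thm}\label{t:descent}
If $\Sigma$ is Zoll of even dimension $m\ge6$, then at every prime $\ell(\theta)$ lies in the image of $q^*:\pi^0(\RP^m)\to\pi^0(S^m)$, where $\pi^0$ is stable cohomotopy.
\end{thm}

The class on $\RP^m$ is a parametrized torsion in the sense of Dwyer--Weiss--Williams \cite{DWW}. The idea of using involutions and Waldhausen's $K$-theory to obstruct metrics on exotic spheres is due to Weiss \cite{Weiss}, who applied it to curvature pinching.

\subsection{A logarithm on the cokernel of $J$}

To use Theorem \ref{t:descent} we need to know that $\ell$ loses little information. It is induced by a map of spaces $\ell:SG\to Q_0S^0$. Both spaces contain the cokernel of $J$ space $C$.

\begin{prop}\label{p:log}
At every prime, $\ell$ restricts up to homotopy to a self-equivalence of $C$.
\end{prop}

The map $\ell$ comes from the work of B\"okstedt--Hsiang--Madsen \cite{BHM}. The closest results we know are those of Rognes. He split the suspended cokernel of $J$ off the Whitehead spectrum at odd regular primes \cite{Rog03}, and he determined the Hatcher--Waldhausen map in low degrees at the prime two \cite{Rog02}. We need all primes and degrees, so we give a proof in Section \ref{s:log}. Our formula for $\ell$ resembles Rezk's logarithm \cite{Rezk}, and the homology argument follows the pattern of Kahn--Priddy \cite{KP}.

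\bigbreak
\noindent\textbf{A note on coefficients.}
From Section \ref{s:review} on, a prime $p$ is fixed. Spectra, cohomotopy groups and Burnside rings are $p$-completed, and homology has coefficients in $\F_p$.

\bigbreak
\noindent\textbf{Conventions.}
A \emph{smooth bundle} has compact smooth manifolds as fibres and diffeomorphisms as structure group. Corners are rounded. Maps and homotopies of bundles are fibrewise. For a vector bundle $\xi$ we write $S(\xi)$, $D(\xi)$ and $S^\xi$ for its sphere bundle, disc bundle and fibrewise one-point compactification. The fibrewise join is denoted by $*$.

A \textbf{normal thickening} $\wh Y$ of a smooth bundle $Y$ is the disc bundle of a vector bundle over $Y$ that is stably inverse to the vertical tangent bundle. In each sufficiently large fibre dimension it is unique up to an isomorphism covering the identity of $Y$. A linear disc bundle over $Y$ has the same normal thickenings as $Y$.

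\section{Path bundles of a Zoll sphere}\label{s:paths}

Let $\Sigma$ be a Zoll homotopy sphere of even dimension $m\ge6$, with geodesics of length $1$. A unit speed geodesic thus satisfies $\gamma(s)=\gamma(t)$ exactly when $s-t\in\Z$. By Smale's theorem there is an orientation-preserving homeomorphism $\Sigma\cong S^m$. We use it to identify the two as topological spaces, and we write $A$ for the antipodal map.

\subsection{The bundle of short paths}

Choose $k$ so that $2/\sqrt k$ is less than the injectivity radius, and put
$$\cE(x_0,\dots,x_k)=k\sum_{i=1}^k d(x_{i-1},x_i)^2,\qquad P=\{\cE\le1\}\subset\Sigma^{k+1}.$$
Elements of $P$ are broken geodesics parametrized by $[0,1]$. The function $\cE$ is smooth near $P$. Its critical points with fixed endpoints are the equally subdivided geodesics, and these have length $\sqrt\cE$ \cite[\S16]{Milnor}.

\begin{lemma}\label{l:bundle}
The endpoint map $P\to\Sigma\times\Sigma$ is a smooth bundle over the complement of the diagonal. It descends to the space of unordered pairs of distinct points.
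\end{lemma}

\begin{proof}
A geodesic of length $1$ is closed. So $1$ is a regular value of $\cE$ when the endpoints are fixed and distinct. Away from the diagonal, the endpoint map is therefore proper and is a submersion on both $P$ and $\partial P$. Ehresmann's theorem applies. Reversal of paths is a free involution covering the exchange of endpoints.
\end{proof}

Pull this bundle back along $\{\pm x\}\mapsto\{x,Ax\}$ to obtain a smooth bundle
$$E\to\RP^m.$$
The fibre of $q^*E$ over $x\in\Sigma$ consists of the elements of $P$ running from $x$ to $Ax$.

\subsection{Releasing one endpoint}

Choose $\delta>0$ such that $3\delta$ is less than the injectivity radius and less than $\min_x d(x,Ax)$. Let
$$W=\{(x,y):d(x,y)\ge\delta\},\qquad X=P|_W.$$
Regard both as smooth bundles over $\Sigma$ through the first endpoint. The fibres $W_x$ are discs, by the $h$-cobordism theorem, and $A$ defines a section of $W$. Since $W$ deformation retracts fibrewise to this section, Lemma \ref{l:bundle} gives
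\begin{equation}\label{e:product}
X\cong W\times_\Sigma q^*E .
\end{equation}
On $X_x$ put $r=d(x,x_k)$. The boundary of $X_x$ consists of the faces $r=\delta$ and $\cE=1$. In the next two proofs, differentials are taken with $x$ fixed.

\begin{lemma}\label{l:radial}
Suppose that $d\cE=\kappa\,dr$ with $\kappa\ge0$ at a point of $X_x$ where $r\le2\delta$. Then this point is the minimal geodesic from $x$ to $x_k$, and $\kappa=2r$.
\end{lemma}

\begin{proof}
Varying the intermediate vertices shows that the path is a geodesic $\gamma$ of some length $L$, with $r\le L\le1$. Varying $x_k$ gives $2\dot\gamma(1)=\kappa\nabla r$. Since $\gamma$ is not constant, $\kappa>0$. So $\gamma$ arrives at $x_k$ in the same direction as the minimal geodesic from $x$, and it passes through $x$ at arclength $L-r\in[0,1)$. Geodesics are simple, so $L=r$.
\end{proof}

\begin{prop}\label{p:morse}
The bundle $X$ is isomorphic to a linear disc bundle over $S(T\Sigma)$. The zero section corresponds to the geodesic segments of a fixed length $r_0\in(\delta,2\delta)$.
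\end{prop}

\begin{proof}
Choose a smooth, convex, non-increasing function $\rho$ on $[\delta,\infty)$ with $\rho'(\delta)<-2\delta$ and $\rho=0$ on $[2\delta,\infty)$. Put $H=\cE+\rho(r)$.

Where $r>2\delta$ we have $dH=d\cE\neq0$. By Lemma \ref{l:radial}, the other critical points of $H$ are the minimal geodesics whose length satisfies $2r+\rho'(r)=0$. This equation has a unique solution $r_0\in(\delta,2\delta)$. The critical set is thus a copy of $S(T_x\Sigma)$ in the interior of $X_x$. It is a Morse--Bott minimum: a short segment is a nondegenerate minimum for fixed endpoints, and $(r^2+\rho)''>0$.

At each boundary point there is a strictly inward vector on which $dH$ is negative.
\begin{itemize}
\item On the face $\cE=1$, take a vector which fixes $x_k$ and decreases $\cE$.
\item On the face $r=\delta$, such a vector exists unless $dH=\kappa\,dr$ with $\kappa\ge0$. In that case $d\cE=(\kappa-\rho'(\delta))\,dr$ with coefficient greater than $2\delta$, contradicting Lemma \ref{l:radial}.
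\item At a corner, add to the vector of the first case a small vector with $dr>0$.
\end{itemize}

A partition of unity now gives a vertical vector field on the complement of the critical set in $X$ which strictly decreases $H$ and points strictly inward along the boundary. For small $\epsilon$, the sublevel set $X'=\{H\le\min H+\epsilon\}$ is a linear disc bundle over $S(T\Sigma)$, by the Morse--Bott lemma. The flow identifies the closure of $X\setminus X'$ with a fibrewise collar. Hence $X\cong X'$.
\end{proof}

Combining this with \eqref{e:product} gives a fibre homotopy equivalence
$$g:S(T\Sigma)\hookrightarrow X\to q^*E .$$

\subsection{Removing the disc factor}

The disc bundle $W$ need not be linear. However, it becomes linear after multiplication by an odd-dimensional sphere. For a closed manifold $M$, let $\mathcal C(M)$ be its concordance space, the group of diffeomorphisms of $M\times[0,1]$ fixed near $M\times0$. We use the following case of Hatcher's product formula.

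\begin{thm}[{\cite[Appendix I]{Hatcher}; see also \cite{BL}}]\label{t:hatcher}
Let $N$ be a closed connected manifold with $\chi(N)=0$. The map $\mathcal C(M)\to\mathcal C(M\times N)$, $c\mapsto c\times\mathrm{id}_N$, is zero on $\pi_i$ when $\dim M$ is large compared with $i$.
\end{thm}

\begin{lemma}\label{l:disc}
Let $\zeta$ be the vertical tangent bundle of $W$ along its section. Let $Y\to\Sigma$ be a smooth bundle with fibre $F=S^{m-1}\times D^s$, where $s$ is large. Then there is an isomorphism $W\times_\Sigma Y\cong D(\zeta)\times_\Sigma Y$ which commutes up to homotopy with the projections to $Y$.
\end{lemma}

\begin{proof}
Let $\Diff_0(D^n)$ be the group of diffeomorphisms fixing a small central disc pointwise. It is the concordance space $\mathcal C(S^{n-1})$. Choose a tubular neighbourhood of the section of $W$, and trivialize $W$ compatibly over the two hemispheres. Its clutching function then has the form $a\circ c$, where $a:S^{m-1}\to O(m)$ defines $\zeta$ and $c:S^{m-1}\to\Diff_0(D^m)$ is a based map.

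The clutching functions of the two bundles in the statement differ by $c\times\mathrm{id}_F$. Regard $c\times\mathrm{id}_{D^s}$ as a family in $\Diff_0(D^{m+s})$. Since $\chi(S^{m-1})=0$, Theorem \ref{t:hatcher} extends $c\times\mathrm{id}_F$ over a hemisphere, through diffeomorphisms of $D^{m+s}\times S^{m-1}$ which fix the core $0\times S^{m-1}$ pointwise. This extension gives the isomorphism.

The maps $D^m\times F\to F$ which restrict to the inclusion on the core form a contractible space. This gives the compatibility with the projections.
\end{proof}

\begin{prop}\label{p:linear}
In all sufficiently large dimensions, the normal thickenings of $S(T\Sigma)$ and $q^*E$ are isomorphic by an isomorphism homotopic to $g$.
\end{prop}

\begin{proof}
Let $Y$ be a normal thickening of $q^*E$. The bundle $\zeta\cong A^*T\Sigma$ is stably trivial \cite{KM}. By \eqref{e:product} and Proposition \ref{p:morse}, $W\times_\Sigma Y$ is therefore a normal thickening of $S(T\Sigma)$. Its fibre is $S^{m-1}\times D^s$ for some $s$. After replacing $Y$ by $Y\times D^m$, we may thus assume that the fibre of $Y$ has this form as well. Lemma \ref{l:disc} now identifies $W\times_\Sigma Y$ with $D(\zeta)\times_\Sigma Y$, which is again a normal thickening of $q^*E$.
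\end{proof}

\subsection{The evaluation map}

Let $\lambda$ be the tautological line bundle over $\RP^m$, and let $\lambda^\perp$ be its orthogonal complement. Then $q^*\lambda^\perp=TS^m$. Evaluating paths gives a map
$$\mathrm{ev}:E*S(\lambda)\to\RP^m\times\Sigma=\RP^m\times S^m=S(\lambda^\perp)*S(\lambda).$$
Let $c_\Sigma:\Sigma\times\Sigma\to S^{T\Sigma}$ be the fibrewise map which collapses each $W_x$ to the point at infinity. It is a fibre homotopy equivalence.

\begin{lemma}\label{l:ev}
The map $q^*\mathrm{ev}\circ(g*S^0):S^{T\Sigma}\to\Sigma\times\Sigma$ is homotopy inverse to $c_\Sigma$. In particular, $\mathrm{ev}$ is a fibre homotopy equivalence.
\end{lemma}

\begin{proof}
The path $g(v)$ is obtained from the segment in direction $v$ by moving its endpoint to $Ax$ inside $W_x$. So it is homotopic, relative to its endpoints and continuously in $(x,v)$, to that segment followed by a path in $W_x$. After collapsing $W_x$, only the radial segments remain, and they give the identity of $S^{T\Sigma}$.
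\end{proof}

Cancelling $S(\lambda)$ from $\mathrm{ev}$ gives a \emph{stable} fibre homotopy equivalence
$$f:E\to S(\lambda^\perp)\qquad\text{over }\RP^m.$$
Both $T\Sigma$ and $TS^m$ are stably trivial with Euler number $2$. Since $m$ is even, there is therefore an oriented isomorphism $\psi:T\Sigma\to TS^m$. Give $\Sigma$ the stable framing induced by $\psi$ from the standard framing of $S^m$, and let $\theta\in\pi_m^s$ be its framed bordism class. We identify $\pi_m^s$ with the reduced part of $\pi^0(S^m)$.

\begin{prop}\label{p:unit}
Stably, $q^*f\circ g$ is the composite of $S(\psi)$ with multiplication by the unit $1\pm\theta\in\pi^0(S^m)$.
\end{prop}

\begin{proof}
Use the framing to view $c_\Sigma$ as a family of stable self-maps of $S^m$, that is, as a unit $u_\Sigma\in\pi^0(S^m)$. Define $u_{S^m}$ in the same way. By Lemma \ref{l:ev}, the unit in the statement is $u_{S^m}u_\Sigma^{-1}$.

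The framing also turns $c_\Sigma$ into the Atiyah duality pairing $\mu:\Sigma_+\wedge\Sigma_+\to S^m$. The Pontryagin--Thom fundamental class $[\Sigma]\in\pi_m^s(\Sigma_+)$ satisfies $\mu(-,[\Sigma])=1$. It can be written $[\Sigma]=\iota+\theta\cdot\mathrm{pt}$, where $\iota$ is the reduced class of degree one. Now $\mu(-,\iota)=u_\Sigma$, and $\mu(-,\mathrm{pt})$ is a map $\Sigma\to S^m$ of degree $\pm1$. Hence $u_\Sigma=1\mp\theta$. The standard framing of $S^m$ bounds, so $u_{S^m}=1$.
\end{proof}

\section{Review of $A$-theory, the cyclotomic trace and the cokernel of $J$}\label{s:review}

\subsection{The smooth index theorem}

Let $K(\S)=A(*)$ be Waldhausen's $K$-theory of the sphere spectrum. A family of finite spectra over a space $B$ has a class in $K(\S)^0(B)$, and this class is additive in cofibre sequences. Put $G=GL_1(\S)$, with identity component $SG$. Stable spherical fibrations give a map $BG\to\Omega^\infty K(\S)$. By looping it, a unit $x\in\pi^0(B)^\times$ gives a class $[x]\in K(\S)^{-1}(B)$.

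\begin{thm}[{\cite[Theorem 8.5]{DWW}}]\label{t:DWW}
For a smooth bundle $Y\to B$, the class of the fibrewise suspension spectrum $\Sigma^\infty Y_+$ lies in the image of the unit map $\pi^0(B)\to K(\S)^0(B)$.
\end{thm}

\subsection{The cyclotomic trace}

Let $Z_n$ be the cyclic group of order $p^n$, and let $\S_n$ be the genuine $Z_n$-fixed points of $\S$. This is a commutative ring spectrum with a circle action. The action induces a derivation $d:\S_n^0(B)\to\S_n^{-1}(B)$. The tom Dieck splitting reads
$$\S_n\simeq\S_{n-1}\vee\Sigma^\infty BZ_{n+}.$$
The first summand is included by inflation along $Z_n\to Z_n/Z_1$, which is a ring map. We call the second the \emph{free summand}. Both are preserved by $d$. We use the following facts; see \cite[\S5]{BHM}.

\begin{enumerate}[(T1)]
\item The cyclotomic trace gives maps $\mathrm{tr}_n:K(\S)\to\S_n$ compatible with restriction to subgroups. On the free summands, restriction is the transfer. The circle transfers
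$$t_n:S^1\wedge\Sigma^\infty\CP^\infty_+\to\Sigma^\infty BZ_{n+}$$
identify their common source with the homotopy limit of the free summands.
\item Let $i_n:BZ_n\to\CP^\infty$ be the projection. On the free summand, $d$ equals $t_n\circ i_n$ up to a multiple of $\eta$.
\end{enumerate}

Projecting to the free summands and collapsing $\CP^\infty$ to a point defines
$$\beta:K(\S)\to S^1\wedge\Sigma^\infty\CP^\infty_+\to S^1\wedge\S .$$
The composite of $\beta$ with the unit $\S\to K(\S)$ is null, since $\pi_0(S^1\wedge\S)=0$. Let $b$ be the restriction of $\Omega^\infty\beta$ to $BG$. The \textbf{logarithm} is
$$\ell=\Omega b:G\to QS^0,\qquad \ell(x)=\beta[x].$$
It is a loop map, so $\ell(xy)=\ell(x)+\ell(y)$. For $\theta\in\pi_m^s$ we abbreviate $\ell(1+\theta)$ to $\ell(\theta)$.

A unit $x\in\pi^0(B)^\times$ has a norm $N_nx\in\S_n^0(B)^\times$, its $p^n$-fold smash power. The following is the usual formula for the trace of a unit; compare \cite{Sch}.

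\begin{lemma}\label{l:dlog}
We have $2\,\mathrm{tr}_n[x]=2\,(N_nx)^{-1}d(N_nx)$.
\end{lemma}

\begin{proof}
By the construction in \cite{BHM}, the restriction of $\mathrm{tr}_n$ to $BG$ is the composite
$$BG\to\Lambda BG\simeq B^{cy}G\to\Omega^\infty\S_n .$$
The first map includes the constant loops. The second is multiplicative and circle-equivariant, and it restricts to $N_n$ on $G=\Omega BG$.

View $x$ as a family of based loops in $BG$. Rotate these loops and divide by the unrotated ones, using the group structure of $\Lambda BG$. This gives a map $S^1\wedge B_+\to\Lambda BG\simeq BG\times G$. Its first component is adjoint to $x$. Its second component is $\eta\cdot x$, which vanishes when $x$ is replaced by $x^2$. So for $x^2$ this family is homotopic to the family of constant loops. Its image in $\S_n$ is $(N_nx^2)^{-1}d(N_nx^2)$. Both sides of the formula are additive in $x$, and the lemma follows.
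\end{proof}

\subsection{The cokernel of $J$}

Let $j$ be the connective image of $J$ ring spectrum, and let $c$ be the fibre of the unit $e:\S\to j$. Put $C=\Omega^\infty c$, and let $J$ be the base component of $\Omega^\infty j$. Translation by $1$ identifies $C$ with the fibre of the multiplicative map $e:SG\to J_\otimes$. We need the following classical facts.

\begin{enumerate}[(J1)]
\item The fibrations $C\to Q_0S^0\to J$ and $C\to SG\to J_\otimes$ split as products of spaces \cite{May,MM}. For even $m>0$, the group $\pi_mJ$ is zero unless $p=2$ and $m\equiv0,2\pmod 8$, in which case it is $\Z/2$. If $8\mid m$, the image of the classical $J$-homomorphism maps isomorphically onto it.

\item The space $C$ is simply connected and $K$-acyclic, so every map $C\to J$ is null-homotopic \cite{HS}.

\item The algebra $H_*(Q_0S^0)$ is free graded-commutative on Dyer--Lashof classes $x_I$ of lengths $l(I)\ge1$ \cite[Part I]{CLM}. Let $Q$ be its module of indecomposables, and let $Q_l$ be the span of the $x_I$ of length at most $l$. Then $Q_l$ is the image of the reduced homology of the symmetric group on $p^l$ letters. The cohomology of symmetric groups is detected on elementary abelian subgroups \cite{Quillen}. Consequently, for $V=(\Z/p)^l$, the class $[V]-p^l:BV\to Q_0S^0$ maps $\widetilde H_*(BV)$ onto $Q_l/Q_{l-1}$.

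\item Let $R\subset H_*(SG)$ be the Hopf subalgebra generated by the images of the maps
$$1+a([Z_1]-p):BZ_1\to SG,$$
where $a=1$ for odd $p$ and $a=1,2$ for $p=2$. Explicitly, $R$ is generated by the $x_I$ of length one and, for $p=2$, the classes $x_{(s,s)}$. The quotient $H_*(SG)/\!/R$ is free graded-commutative on the $x_I$ with $l(I)\ge2$, indexed as in (J3). The map $e_*:H_*(SG)\to H_*(J_\otimes)$ is injective on $R$. See \cite[Part II, \S\S5, 10, 12]{CLM}.
\end{enumerate}

\section{Computation of the logarithm}\label{s:log}

\subsection{Burnside rings}

Let $V$ be an elementary abelian $p$-group. By the Segal conjecture \cite{Carlsson}, $\pi^0(BV)$ is the $p$-completed Burnside ring $A(V)$. This ring is torsion-free. Its elements are determined by their marks $\varphi_K$, which count the fixed points of the subgroups $K\le V$.

\begin{prop}\label{p:marks}
Let $x$ be a virtual $V$-set of cardinality $1$, and let $L_K$ be the $p$-adic logarithm of $\varphi_K(x)$. Then
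\begin{equation}\label{e:marks}
\varphi_K(\ell(x))=\frac1p\Big((p-|K|)L_K+(p-1)\sum_{[K:K']=p}L_{K'}\Big).
\end{equation}
\end{prop}

\begin{proof}
Both sides are additive in $x$ and take values in $\mathbb Q_p$. All marks of $x$ are $1$ modulo $p$. So we may replace $x$ by a high $p$-power and assume that it is close to $1$.

The norm $N_nx$ is represented by the virtual $(V\times Z_n)$-set $\mathrm{Map}(Z_n,x)$. For $n\ge1$, let $w_n\in A(V\times Z_n)$ be the quotient of $N_nx$ by the inflation of $N_{n-1}x$. At subgroups containing $Z_1$, its marks are $1$. Every other subgroup is the graph $\Gamma_\chi$ of a homomorphism $\chi:K\to Z_1$ with $K\le V$. Counting the orbits of $\Gamma_\chi$ on $Z_n$ gives
$$\log\varphi_{\Gamma_\chi}(w_n)=p^{n-1}\cdot
\begin{cases}(p-1)L_K,&\chi=0,\\ L_{\ker\chi}-L_K,&\chi\ne0.\end{cases}$$

Since $x$ is close to $1$, the element $y=\log w_1$ is defined and is $p^2$ times a $\Z_p$-combination of $Z_1$-free orbits. Let $y_n$ be its induction to $V\times Z_n$. Comparing marks shows that $w_n=\exp(y_n)$. This series converges integrally, because $y_n$ is divisible by $p^2$.

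Restrict to a finite skeleton $B$ of $BV$. Since $d$ is a derivation,
$$(N_nx)^{-1}d(N_nx)=(\text{an inflated class})+dy_n,$$
and $dy_n$ lies in the free summand. On free summands, induction is the natural map $BZ_1\to BZ_n$. Hence $i_ny_n=i_1y$.

Let $z:B_+\to\Sigma^\infty\CP^\infty_+$ be the stable class for which $t_nz$ is the free component of $\mathrm{tr}_n[x]$ for all $n$. By Lemma \ref{l:dlog} and (T2), we have $2t_n(z-i_1y)=0$ for every $n$. The groups involved are finitely generated over $\Z_p$, so there is no $\lim^1$ term. By (T1), $2z=2i_1y$.

Now collapse $\CP^\infty$ to a point. This sends $z$ to $\ell(x)$, and it sends $i_1y$ to the orbit set $y/Z_1$. Passing to the limit over skeleta and dividing by $2$ in $A(V)$ gives $\ell(x)=y/Z_1$. Finally,
$$\varphi_K(y/Z_1)=\frac1p\sum_{\chi:K\to Z_1}\varphi_{\Gamma_\chi}(y).$$
There are $|K|-1$ nonzero homomorphisms $\chi$, and each subgroup of index $p$ is the kernel of $p-1$ of them. This gives \eqref{e:marks}.
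\end{proof}

\begin{lemma}\label{l:coefficient}
\begin{enumerate}[(1)]
\item If $V=\Z/p$ and $x$ has cardinality $1$, then $\ell(x)=0$.
\item If $V=(\Z/p)^l$ with $l\ge2$, and $x_V=1+[V]-p^l$, then the coefficient of the free orbit in $\ell(x_V)$ is a $p$-adic unit.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $L_1=0$, formula \eqref{e:marks} vanishes when $K$ has rank at most one. This proves (1).

For $x_V$, every nontrivial $K$ has $L_K=L:=\log(1-p^l)$. So \eqref{e:marks} equals $(p-1)L/p$ whenever $K$ has rank at least two. Let $\mu$ be the M\"obius function of the subgroup lattice. It sums to zero over all subgroups, so its sum over the subgroups of rank at least two is
$$-1+\frac{p^l-1}{p-1}=\frac{p^l-p}{p-1}.$$
The coefficient of the free orbit is therefore
$$\frac1{p^l}\sum_K\mu(1,K)\,\varphi_K(\ell(x_V))=(p^{l-1}-1)\frac{L}{p^l}.$$
For $l\ge2$ the valuation of $L$ is exactly $l$, also when $p=2$.
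\end{proof}

\subsection{Homology}

\begin{proof}[Proof of Proposition \ref{p:log}]
The map $\ell_*:H_*(SG)\to H_*(Q_0S^0)$ is a map of Hopf algebras. By Lemma \ref{l:coefficient}(1), it factors through $H_*(SG)/\!/R$. Let $\mathcal P$ be the quotient of $H_*(Q_0S^0)$ by the generators of length one. We claim that the induced map
\begin{equation}\label{e:hopf}
H_*(SG)/\!/R\to\mathcal P
\end{equation}
is an isomorphism.

For $V=(\Z/p)^l$ with $l\ge2$, write
$$\ell(x_V)=\sum_{K\le V}n_K\big([V/K]-|V/K|\big).$$
On each skeleton of $BV$ the reduced cohomotopy group is a finite $p$-group, so the $n_K$ may be taken to be integers there. A sum of maps to $Q_0S^0$ induces the sum of the induced maps into $Q$. The terms with $K\ne1$ land in $Q_{l-1}$, and $n_1$ is prime to $p$ by Lemma \ref{l:coefficient}(2). By (J3) and induction on $l$, the image of $\ell_*$ maps onto $Q/Q_1$. Hence \eqref{e:hopf} is onto. Its source and target have the same finite dimension in each degree, by (J3) and (J4). This proves the claim.

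By (J1), $H_*(C)$ is a subcoalgebra of $H_*(SG)$. Suppose that $z\in H_*(C)$ is primitive and that $\ell_*z=0$. By the claim, $z$ vanishes in $H_*(SG)/\!/R$. Being primitive, it lies in $R$. But $e_*z=0$, and $e_*$ is injective on $R$, so $z=0$. A map of connected coalgebras which is injective on primitives is injective. Thus $\ell|_C$ is injective in homology.

By (J2), $\ell|_C$ lifts to the fibre $C$ of $Q_0S^0\to J$. The lift is a self-map of $C$ which is injective on homology of finite type. It is therefore a homology isomorphism, hence an equivalence.
\end{proof}

\section{Proof of the order bound}\label{s:proof}

\subsection{Torsion of a stable equivalence}

Fix $F=S^{m-1}\times D^s$. A smooth $F$-bundle $Y\to B$ determines a stable spherical fibration $\sigma(Y):B\to BG$. There is a fibrewise cofibre sequence $Y_+\to S^0\to Y*S^0$. Since $m$ is even, the image of $\sigma(Y)$ in $K(\S)^0(B)$ is thus $1-[\Sigma^\infty Y_+]$. By Theorem \ref{t:DWW}, $b\circ\sigma(Y)$ is null-homotopic. Fix one null-homotopy for the universal bundle over $B\Diff(F)$, and pull it back to all $F$-bundles.

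A stable fibre homotopy equivalence $f:Y\to Y'$ of $F$-bundles is a homotopy from $\sigma(Y)$ to $\sigma(Y')$. Apply $b$ to it, and close it up with the two null-homotopies. The result is a class
$$\tau(f)\in[B,\Omega\,\Omega^\infty(S^1\wedge\S)]=\pi^0(B).$$
The following properties are immediate from the definition.

\begin{enumerate}[(i)]
\item The class $\tau(f)$ depends only on the homotopy class of $f$. It is natural under pullback and additive under composition.
\item If $f$ is an isomorphism of smooth bundles, then $\tau(f)=0$.
\item If $\sigma(Y)$ is trivial and $f:Y\to Y$ is multiplication by a unit $u\in\pi^0(B)^\times$, then $\tau(f)=\ell(u)$.
\end{enumerate}

Applying Theorem \ref{t:DWW} to linear sphere bundles shows in the same way that $b$ is null on $BO(n)$ for every $n$. Hence
\begin{equation}\label{e:imJ}
\ell\ \text{vanishes on the image of the classical $J$-homomorphism.}
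\end{equation}
In particular, $\ell(\theta)$ does not depend on the framing of $\Sigma$.

\subsection{Descent to projective space}

\begin{proof}[Proof of Theorem \ref{t:descent}]
Take normal thickenings of $E$ and $S(\lambda^\perp)$ of the same large dimension. By Proposition \ref{p:linear}, both have fibre $F=S^{m-1}\times D^s$. The stable equivalence $f$ of Section \ref{s:paths} thus has a torsion $\tau(f)\in\pi^0(\RP^m)$.

Pull back to $S^m$. On normal thickenings, $g$ is homotopic to a bundle isomorphism by Proposition \ref{p:linear}, and so is $S(\psi)$. Both have zero torsion by (ii). The stable spherical fibration of $TS^m$ is trivial. Proposition \ref{p:unit}, together with (i) and (iii), now gives
$$q^*\tau(f)=\tau(q^*f\circ g)=\ell(1\pm\theta)=\pm\ell(\theta).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:order}]
We have $q\circ A=q$, so $\ell(\theta)$ is invariant under $A^*$ by Theorem \ref{t:descent}. Since $m$ is even, $A$ has degree $-1$ and acts by $-1$ on $\pi_m^s$. Hence $\ell(2\theta)=0$.

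By (J1), the group $\pi_mJ$ is killed by $2$, so $2\theta\in\pi_mC$. Proposition \ref{p:log} gives $2\theta=0$. This holds at every prime. For even $m$, the map $\Theta_m\to\pi_m^s/\mathrm{im}\,J$ is injective \cite{KM}. Therefore $2\Sigma=0$.
\end{proof}

\section{Computations at the prime two}

Now let $p=2$. We use the following standard values \cite{Toda,Rav}.
\begin{itemize}
\item The spectrum $c$ is $5$-connected, with $\pi_6c=\Z/2\{\nu^2\}$, $\pi_7c=0$ and $\pi_8c=\Z/2$.
\item We have $\nu\cdot\pi_8^s=0$.
\item We have $\pi_{16}^s\cong(\Z/2)^2$, and its two elements outside the image of $J$ have Adams filtration $2$.
\end{itemize}
Let $I_m\subset\pi_mc\subset\pi_m^s$ be the image of $q^*$ on the reduced group $\widetilde c^{\,0}(\RP^m)$.

\begin{lemma}\label{l:inI}
Let $m\ge6$ be even with $m\not\equiv2\pmod8$. If $\Sigma$ is a Zoll homotopy $m$-sphere, then $\ell(\theta)\in I_m$. Moreover, $\ell(\theta)=0$ only if $\theta$ lies in the image of $J$ at the prime two.
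\end{lemma}

\begin{proof}
By (J1), $\theta$ is the sum of a class $\theta'\in\pi_mC$ and a class in the image of $J$. By \eqref{e:imJ} and Proposition \ref{p:log}, $\ell(\theta)=\ell(\theta')$ lies in $\pi_mC$, and it vanishes only if $\theta'=0$. Compose the map $\RP^m\to Q_0S^0$ of Theorem \ref{t:descent} with a retraction $Q_0S^0\to C$ given by (J1). The composite still pulls back to $\ell(\theta)$.
\end{proof}

\begin{lemma}\label{l:I}
We have $I_8=0$ and $I_{14}=0$. For every even $m$, the elements of $I_m$ have Adams filtration at least $3$.
\end{lemma}

\begin{proof}
Let $t$ generate $H^1(\RP^\infty)$.

\emph{The case $m=8$.} The map $q$ attaches the top cell of $\RP^9$. So it suffices to extend every map $\RP^8\to c$ over $\RP^9$. We may replace $c$ by its Postnikov section through degree $8$. This has two stages, and its $k$-invariant is a combination of $\Sq^3$ and $\Sq^2\Sq^1$. Both operations kill $t^6\in H^6(\RP^9)$. Restriction from $\RP^9$ to $\RP^8$ is onto on $H^6$ and $H^8$. It is therefore onto on maps to the Postnikov section.

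\emph{The case $m=14$.} Every map $\RP^{14}\to c$ factors through $\RP^{14}/\RP^5$. Since $S^{15}$ has eight independent vector fields, the top cell of $\RP^{15}/\RP^6$ splits off stably \cite{James}. Hence $q:S^{14}\to\RP^{14}/\RP^5$ factors stably through the bottom cell $S^6$. It follows that $I_{14}\subset\nu^2\cdot\pi_8^s=0$.

\emph{The filtration.} The map $q$ is zero in reduced mod $2$ cohomology, so it has filtration at least $1$. It suffices to show that a stable map $\phi:\RP^m\to\S$ which factors through $c$ has filtration at least $2$. Let $\iota$ be the bottom class in the cohomology of the cofibre of $\phi$. We must show that $\Sq^i\iota=0$ for all $i>0$.

This holds for $i=1$ by degree. It holds for $i=2$ because $\phi$ is null on $\RP^1$. Suppose that $i$ is minimal with $\Sq^i\iota\neq0$. Then $i\ge4$ is a power of two, and $\Sq^i\iota$ is the suspension of $t^{i-1}$. Since $m$ is even, $i\le m$. So $\Sq^1\Sq^i\iota$ is the suspension of $t^i$, which is nonzero. This contradicts the minimality of $i$ and the Adem relation
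$$\Sq^1\Sq^i=\Sq^2\Sq^{i-1}+\Sq^i\Sq^1 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:low}]
(1) The groups $\Theta_8$, $\Theta_{14}$ and $\Theta_{16}$ have order two \cite{KM}. By Lemma \ref{l:inI}, it suffices to show that $I_m=0$. For $m=8$ and $m=14$ this is Lemma \ref{l:I}. The nonzero element of $\pi_{16}c$ lies outside the image of $J$, so it has Adams filtration $2$. Hence $I_{16}=0$ by the same lemma.

(2) The case $j=3$ is contained in (1). For $m=2^j\ge16$, Mahowald's class $\eta_j\in\pi_m^s$ has Adams filtration $2$ \cite{Mah}, while the image of $J$ in this degree has higher filtration. So the component $\eta_j'\in\pi_mc$ of $\eta_j$ has filtration $2$, and it does not lie in $I_m$. By Proposition \ref{p:log}, there is a class $\theta\in\pi_mc$ with $\ell(\theta)=\eta_j'$. Since $4\mid m$, this class is represented by a homotopy sphere \cite{KM}. By Lemma \ref{l:inI}, that sphere has no Zoll metric.
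\end{proof}

\end{document}
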